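\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\fg{\mathfrak{g}}
\newcommand\fsl{\mathfrak{sl}}
\newcommand\bi{\mathbf{i}}
\newcommand\bS{\mathbf{S}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\hgt}{ht}

\title{A Selberg integral for every simple Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The multivariate hook length formula for a $d$-complete poset evaluates an integral over its order polytope. We show that it is a degenerate case of a Selberg integral, and that there is such an integral for every one-dimensional weight space of every finite-dimensional irreducible representation of a simple Lie algebra. This proves the Mukhin--Varchenko conjecture, in all types and with an explicit chain of integration, for the tensor product of a finite-dimensional module with a generic Verma module. The formula also holds for all extremal weights of symmetrizable Kac--Moody algebras. Our approach is to replace the toggles of RSK by an identity between integrals.
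\end{abstract}

\section{Introduction}

The number of linear extensions of a $d$-complete poset $P$ is given by a product over its hooks. Nguyen, Vulakh and Woodruff~\cite{NVW} recently used a generalization of RSK to give a combinatorial proof of the multivariate form of this statement, which is due to Nakada~\cite{Nak} and Naruse--Okada~\cite{NO}. Give each diagonal $D$ of $P$ a variable $x_D$, and let $H_p(x)$ be the hook polynomial of $p\in P$. Cutting the order polytope $\mathcal O(P)$ into one simplex for each linear extension turns the formula into
\begin{equation}\label{eq:hook}
\int_{\mathcal O(P)}\prod_{p\in P}t_p^{x_{D(p)}-1}\,dt=\prod_{p\in P}\frac1{H_p(x)} .
\end{equation}
One would like to know how far such product formulas extend. The best known multiple integral with a product formula is that of Selberg~\cite{Sel}, and our result is that the two belong to a single family indexed by Lie-theoretic data.

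The existence of such a family was predicted by Mukhin and Varchenko~\cite{MV}. Let $\fg$ be a simple Lie algebra, let $\lambda$ and $\mu$ be highest weights, and give each variable $t_a$ a color $i_a$, which is a node of the Dynkin diagram. The associated \emph{master function} is
\[
\Phi=\prod_a t_a^{-(\mu,\alpha_{i_a})}(1-t_a)^{-(\lambda,\alpha_{i_a})}\prod_{a<b}(t_a-t_b)^{(\alpha_{i_a},\alpha_{i_b})}.
\]
Suppose that the tensor product of the two highest weight modules has a one-dimensional space of singular vectors of weight $\lambda+\mu-\sum_a\alpha_{i_a}$. Their conjecture, in the form taken up in~\cite{TV3,War}, says that the integral of $|\Phi|^\gamma$ over a suitable real chain is then a product of gamma functions. It specifies neither the chain nor the product.

For $\fsl_2$ the conjecture is Selberg's theorem. When $\lambda$ is a multiple of the highest weight of the vector representation, it was proved by Tarasov--Varchenko~\cite{TV3} for $\fsl_3$ and by Warnaar~\cite{War} for $\fsl_n$. Mimachi--Takamuki~\cite{MT} treated the vector representations of types $B$, $C$ and $D$. See~\cite{FW} for a survey. We know of no earlier result that covers all types.

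Our goal is to prove the conjecture for every $\fg$ when one module is a finite-dimensional module $V$ and the other is a Verma module with generic highest weight $\mu$. The singular vectors of weight $\mu+\nu$ then form a space isomorphic to the weight space $V[\nu]$, so the hypothesis is $\dim V[\nu]=1$. We put $x_i=1-\gamma(\mu,\alpha_i)$. Our chain is a combination of simplices, one for each ordering of the colors, with coefficients read off from the quantum group at $q=e^{\pi\sqrt{-1}\gamma}$. Write $S_\nu$ for the integral over this chain. The role of the hooks is played by the positive roots $\alpha$, each counted $a_\alpha(\nu)$ times, where $a_\alpha(\nu)$ is the largest $j$ for which $\nu+j\alpha$ is a weight of $V$.

\begin{mainthm}
Let $V$ be an irreducible integrable highest weight module for a symmetrizable Kac--Moody algebra $\fg$, and let $\dim V[\nu]=1$. Assume that $\fg$ is finite-dimensional or that $\nu$ is extremal. Put $g_\alpha=\gamma(\alpha,\alpha)/2$, and define a linear function $\xi$ on the root lattice by $\xi(\alpha_i)=x_i-g_{\alpha_i}$. Then, for $|\gamma|$ small and $\re x_i\ge2$,
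\[
S_\nu=\kappa_\nu\prod_{\alpha>0}\ \prod_{j=1}^{a_\alpha(\nu)}
\frac{\Gamma(\xi(\alpha)+jg_\alpha)}{\Gamma(1+\xi(\alpha)-\gamma(\nu,\alpha)-jg_\alpha)},
\]
where $\kappa_\nu$ is the product of gamma functions of $\gamma$ given in Definition~\ref{def:norm}.
\end{mainthm}

Every $d$-complete poset comes from an extremal weight. In that case the chain is the order polytope, and we obtain a Selberg integral (Corollary~\ref{cor:dc}) which at $\gamma=0$ is \eqref{eq:hook}.

We do not settle the conjecture in all cases. The theorem says nothing about two finite-dimensional modules whose space of singular vectors is one-dimensional although the weight space $V[\nu]$ is larger. Also, our $\lambda$ is integral, while the type $A$ formulas of~\cite{TV3,War} allow an arbitrary exponent at $t=1$.

Several earlier ideas enter. The description of chains by quantum groups goes back to~\cite{FeW}; see also~\cite{KP}. The differential equation in Section~\ref{sec:toggle} is of the kind found by Kaneko~\cite{Kan}. The operator $A(z)$ is a version of the dynamical Weyl group of~\cite{TVd,EV}, and the symmetry that it expresses is expected from Toda field theory~\cite{FL}. For extremal weights in symmetric type, discrete relatives of our formula were conjectured by Okada~\cite{Oka} and by Dinkins--Krylov--Lance~\cite{DKL}. The latter report a proof in progress of their conjecture in types $ADE$ by Nakajima, Okounkov and Zhou. We use none of these results.

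We give the definitions in Section~\ref{sec:defs} and some lemmas in Section~\ref{sec:prelim}. Section~\ref{sec:toggle} proves the basic identity for one color, Section~\ref{sec:refl} transfers it to $\fg$, and Section~\ref{sec:proof} proves the theorem.

\subsection*{Proof sketch of Theorem~\ref{thm:main}}

The RSK map of~\cite{NVW} toggles one diagonal at a time while its neighbors are held fixed. We likewise hold all colors but one fixed, and show that the integral over the remaining color $i$ equals an integral with a different number of variables. This relates $S_\nu(\xi)$ to $S_{s_i\nu}(s_i\xi)$. For an extremal weight, repeating this step removes every variable.

For other weights, no sequence of such steps reaches the empty integral. Instead we divide $S_\nu$ by the predicted product and use the steps to continue the quotient from one Weyl chamber to the next. By Bochner's tube theorem the quotient is entire, and we show that it is a polynomial. The condition $\dim V[\nu]=1$ forces its degree to be zero, and a residue computation finds the constant.

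\section{Definitions}\label{sec:defs}

Let $\fg$ be a symmetrizable Kac--Moody algebra with simple roots $\alpha_i$, Weyl group $W$, and an invariant form for which the numbers $d_i=(\alpha_i,\alpha_i)/2$ are positive integers. Products over $\alpha>0$ run over positive real roots. Fix a dominant integral weight $\lambda$. Let $V$ be the irreducible $U_q(\fg)$-module over $\mathbb Q(q)$ with highest weight vector $v_\lambda$. It has the same weight multiplicities as the corresponding $\fg$-module, which is its limit at $q=1$~\cite[Chapter~3]{HK}. We write $E_i,F_i,K_i$ for the generators and $F_i^{(k)}$ for divided powers. The weights in $W\lambda$ are called \emph{extremal}.

\begin{definition}
A \emph{word} for a weight $\nu$ is a sequence $\bi=(i_1,\dots,i_n)$ with $\nu=\lambda-\sum_a\alpha_{i_a}$. Its length is $n=\hgt(\lambda-\nu)$. We put $F_\bi=F_{i_n}\cdots F_{i_1}$ and
\[
I_\bi=\int_{1>t_1>\dots>t_n>0}\ \prod_at_a^{x_{i_a}-1}(1-t_a)^{-\gamma(\lambda,\alpha_{i_a})}\prod_{a<b}(t_a-t_b)^{\gamma(\alpha_{i_a},\alpha_{i_b})}\,dt .
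\]
\end{definition}

We regard $I_\bi$ as a function of $\xi$, where $\xi_i=\xi(\alpha_i)=x_i-\gamma d_i$. The Weyl group acts by $(w\xi)(\beta)=\xi(w^{-1}\beta)$. We write $g_i=\gamma d_i$. For $0\le k\le m$, put
\begin{equation}\label{eq:sigma}
C_{m,k}(g)=\prod_{j=1}^k\frac{\Gamma(1-g)\,\Gamma(1-(m+1-j)g)}{\Gamma(1-jg)},\qquad
\sigma_{m,k}(z)=C_{m,k}(g)\prod_{j=1}^k\frac{\Gamma(z+jg)}{\Gamma(1+z-(m-2k+j)g)} .
\end{equation}

\begin{definition}\label{def:norm}
Let $\dim V[\nu]=1$. We define a vector $v_\nu$ spanning $V[\nu]$ and a constant $\kappa_\nu$ recursively, starting from $v_\lambda$ and $\kappa_\lambda=1$. If $\nu\ne\lambda$, choose $i$ with $k=a_{\alpha_i}(\nu)>0$. Put $\nu'=\nu+k\alpha_i$ and $m=\langle\nu',\alpha_i^\vee\rangle$, and set
\[
v_\nu=F_i^{(k)}v_{\nu'},\qquad \kappa_\nu=C_{m,k}(g_i)\,\kappa_{\nu'} .
\]
\end{definition}

Lemma~\ref{lem:weights} shows that $V[\nu']$ is again one-dimensional and that $v_\nu\neq0$, both for $V$ and for its classical limit. Any sequence of choices of $i$ may be used.

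\begin{definition}
Let $\dim V[\nu]=1$. For each word $\bi$ for $\nu$, define $c_\bi(q)$ by $F_\bi v_\lambda=c_\bi(q)v_\nu$. The \emph{Selberg integral} of $\nu$ is
\[
S_\nu=\sum_\bi c_\bi\big(e^{\pi\sqrt{-1}\gamma}\big)\,I_\bi .
\]
\end{definition}

The rational function $c_\bi$ is regular at $q=1$, since $v_\nu$ has a nonzero classical limit. It is invariant under $q\mapsto q^{-1}$, so for small real $\gamma$ the sum is an integral of $|\Phi|^\gamma$ over a real chain. Finally, put
\[
G_\nu(\xi)=\prod_{\alpha>0}\ \prod_{j=1}^{a_\alpha(\nu)}
\frac{\Gamma(\xi(\alpha)+jg_\alpha)}{\Gamma(1+\xi(\alpha)-\gamma(\nu,\alpha)-jg_\alpha)} .
\]
If $\nu$ is extremal then $a_\alpha(\nu)=\max(0,-\langle\nu,\alpha^\vee\rangle)$, so this product is finite.

\begin{theorem}\label{thm:main}
Let $\dim V[\nu]=1$, and assume that $\fg$ is finite-dimensional or that $\nu$ is extremal. Then
\[
S_\nu=\kappa_\nu\,G_\nu(\xi)
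\]
for all complex $\gamma$ of sufficiently small modulus and all $x$ with $\re x_i\ge 2$ for every $i$.
\end{theorem}

The identity extends to other values of the parameters by analytic continuation. Besides the extremal weights, the theorem covers infinite families in types $A$, $B$ and $G_2$; the weights of multiplicity one are classified in~\cite{BZ}.

\begin{example}\label{ex:selberg}
Let $\fg=\fsl_2$, let $\lambda$ have weight $m$, and let $\nu=\lambda-k\alpha_1$. There is one word, with coefficient $[k]!$, where $[j]=\sin(\pi jg)/\sin(\pi g)$ and $g=g_1$. Since $[j]\,\Gamma(jg)/\Gamma(g)=\Gamma(1-g)/\Gamma(1-jg)$, Selberg's formula~\cite{Sel} reads $S_\nu=\sigma_{m,k}(\xi_1)$. This is Theorem~\ref{thm:main} for $\fsl_2$.
\end{example}

\begin{example}
Let $\fg=\fsl_3$, $\lambda=2\omega_1$ and $\nu=\lambda-2\alpha_1-\alpha_2$, with $v_\nu=F_2F_1^{(2)}v_\lambda$. The Serre relation gives $S_\nu=2\cos(\pi\gamma)I_{112}+I_{121}$, and $a_\alpha(\nu)=1$ for all three positive roots. At $\gamma=0$ the theorem says
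\[
\frac{2}{x_2(x_1+x_2)(2x_1+x_2)}+\frac1{x_1(x_1+x_2)(2x_1+x_2)}=\frac1{x_1x_2(x_1+x_2)} .
\]
\end{example}

For $d$-complete posets we use the diagonals, adjacency of diagonals, and hook vectors of~\cite{NVW}. Let $h_p$ be the hook length of $p$, let $\mathcal O(P)$ be the set of order-preserving maps $t\colon P\to(0,1)$, and let $B$ be the beta function.

\begin{corollary}\label{cor:dc}
Let $P$ be a connected $d$-complete poset whose maximum lies in the diagonal $D_0$. For $|\gamma|$ small and $\re x_D\ge2$,
\[
\int_{\mathcal O(P)}\prod_{p}t_p^{x_{D(p)}-1}\prod_{p\in D_0}(1-t_p)^{-\gamma}\prod_{\{p,p'\}}|t_p-t_{p'}|^{\gamma e(p,p')}\,dt
=\prod_{p\in P}B\big(H_p(x)-\gamma(h_p-1),\,1-\gamma\big).
\]
Here $e(p,p')$ is $2$ if $p$ and $p'$ lie in the same diagonal, $-1$ if they lie in adjacent diagonals, and $0$ otherwise.
\end{corollary}

\section{Preliminary results}\label{sec:prelim}

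From here until the last step of the proof, $\gamma$ is a small positive real number such that $\gamma$ and $q=e^{\pi\sqrt{-1}\gamma}$ are both transcendental. We regard $V$ as a complex vector space through this value of $q$. The meaning of ``small'', and the constants in $O(\gamma)$, depend only on $\fg$, $\lambda$ and $\nu$.

\begin{lemma}\label{lem:weights}
Let $\dim V[\nu]=1$.
\begin{enumerate}
\item[(1)] Let $\alpha$ be a positive real root and $a=a_\alpha(\nu)$. In the classical module, the space of weight $\nu+a\alpha$ is one-dimensional, and the irreducible $\fsl_2$-module for $\alpha$ that it generates contains the space of weight $\nu$. For simple $\alpha$ the same holds in $V$.
\item[(2)] If $\fg$ is finite-dimensional, then $\sum_{\alpha>0}a_\alpha(\nu)\le\hgt(\lambda-\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every nonzero vector of weight $\nu+a\alpha$ is a highest weight vector for this $\fsl_2$. The weights of the module that it generates fill the whole $\alpha$-string through $\nu$. So the $a$th power of the lowering operator maps the space of weight $\nu+a\alpha$ injectively to the space of weight $\nu$.

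(2) Replacing $\nu$ by $s_i\nu$ adds $\langle\nu,\alpha_i^\vee\rangle$ to both sides, so we may assume that $\nu$ is dominant. Define polynomials $m_\nu(u)$ by
\[
\sum_\nu m_\nu(u)e^\nu=\operatorname{ch}V\cdot\prod_{\alpha>0}\frac{1-e^{-\alpha}}{1-ue^{-\alpha}} .
\]
These are Lusztig's analogues of weight multiplicity. We have $\deg m_\nu\le\hgt(\lambda-\nu)$, and for dominant $\nu$ the coefficients of $m_\nu$ are nonnegative~\cite{Kato,Lus}. Since $m_\nu(1)=1$, it follows that $m_\nu'(1)\le\hgt(\lambda-\nu)$. Differentiating the definition gives
$m_\nu'(1)=\sum_{\alpha>0}\sum_{j\ge1}\dim V[\nu+j\alpha]\ge\sum_{\alpha>0}a_\alpha(\nu)$.
\end{proof}

We will expand our integrands by the binomial series $(1-u)^c=\sum_nb_n(c)u^n$. Note that $|b_n(c)|\le b_n(-|c|)$. Given nonnegative integers $n_{ab}$ indexed by the pairs $a<b$ in a row of $L$ letters, and a gap $j$ between two consecutive letters, let $N_j$ be the sum of the $n_{ab}$ over the pairs that straddle $j$.

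\begin{lemma}\label{lem:sum}
If $|c_{ab}|\le\varepsilon<L^{-2}$ for all $a<b$, then $\displaystyle\sum_{(n_{ab})}\ \prod_{a<b}|b_{n_{ab}}(c_{ab})|\prod_j\frac1{1+N_j}$ converges.
\end{lemma}

\begin{proof}
We have $|b_n(c)|\le C(1+n)^{\varepsilon-1}$. Every pair straddles some gap, and every gap is straddled by at most $L^2$ pairs. Hence $\prod_j(1+N_j)^{-1}\le\prod_{a<b}(1+n_{ab})^{-1/L^2}$.
\end{proof}

For an open set $\Omega$ in a real vector space, the \emph{tube} $T(\Omega)$ is the set of complex vectors with real part in $\Omega$. We will use the convex sets
\[
\mathcal D_i=\{\xi:\ \xi_i>-g_i/2,\ \xi_j>1\text{ for }j\ne i\},\qquad
\mathcal E_i=\{\xi:\ |\xi_i|<g_i/2,\ \xi_j>2\text{ for }j\ne i\}.
\]
For small $\gamma$ we have $\mathcal E_i\subset\mathcal D_i\cap s_i\mathcal D_i$.

\begin{lemma}\label{lem:int}
Let $\bi$ be a word of length $n$. Put $\beta_a=\alpha_{i_a}+\dots+\alpha_{i_n}$ and $B_a=\xi(\beta_a)+\gamma(\beta_a,\beta_a)/2$. Put $c_{0b}=-\gamma(\lambda,\alpha_{i_b})$, and $c_{ab}=\gamma(\alpha_{i_a},\alpha_{i_b})$ for $1\le a<b$.
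\begin{enumerate}
\item[(1)] $I_\bi$ converges absolutely on each $T(\mathcal D_i)$, and is holomorphic and bounded there.
\item[(2)] If $\omega(\alpha_j)>0$ for all $j$, then $I_\bi(\tau\omega)=O(\tau^{-n+O(\gamma)})$ as $\tau\to+\infty$.
\item[(3)] $I_\bi$ is continued meromorphically in $\xi$ by the series
\[
I_\bi=\sum_{(n_{ab})}\ \prod_{0\le a<b\le n}b_{n_{ab}}(c_{ab})\prod_{a=1}^n\frac1{B_a+N_a},
\]
where the gap $a$ lies between the letters $a-1$ and $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t_0=1$ and $u_a=t_a/t_{a-1}$. Then
\[
I_\bi=\int_{(0,1)^n}\prod_au_a^{B_a-1}\prod_{0\le a<b\le n}(1-u_{a+1}\cdots u_b)^{c_{ab}}\,du .
\]
The second product is at most $\prod_a(1-u_a)^{-C\gamma}$, even if each $c_{ab}$ is replaced by $-|c_{ab}|$. On $T(\mathcal D_i)$ we have $\re B_a\ge g_i/2$ if $\beta_a$ is a multiple of $\alpha_i$, and $\re B_a\ge1/2$ otherwise. Comparison with a product of beta integrals gives (1) and (2). It also allows termwise integration of the binomial series, which with Lemma~\ref{lem:sum} gives (3).
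\end{proof}

Bochner's tube theorem~\cite[Theorem~2.5.10]{Hor} states that a holomorphic function on the tube over a connected open set extends to the tube over its convex hull. The extension takes no new values, as one sees by applying the theorem to $1/(f-c)$.

\begin{lemma}\label{lem:tube}
Let $\Omega_1,\dots,\Omega_L\subset\RR^d$ be convex and open, and let $f_l$ be holomorphic of polynomial growth on $T(\Omega_l)$. Suppose that $f_l=f_{l+1}$ on a nonempty open set for each $l<L$. Suppose also that $\Omega_1$ contains a translate of a nonempty open convex cone $\mathcal C$, and that $\Omega_L$ contains a translate of $-\mathcal C$. Then $f_1$ is a polynomial.
\end{lemma}

\begin{proof}
Suppose that $f_1,\dots,f_l$ have a common extension to the tube over a convex open set $\Omega$ containing $\Omega_1,\dots,\Omega_l$. It agrees with $f_{l+1}$ over $\Omega\cap\Omega_{l+1}$, because this set is connected. Bochner's theorem then gives a common extension over the convex hull of $\Omega\cup\Omega_{l+1}$. By induction, all the $f_l$ extend to one entire function $f$.

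Fix $z^0\in\CC^d$ and put $R=C(1+|z^0|)$, where $C$ is a large constant. The part of $\bigcup_l\Omega_l$ in the ball of radius $R$ is connected, and its convex hull contains $\re z^0$. On the tube over this part, the function $f(z)\exp\big(\sum_j(z_j-z^0_j)^2/R^2\big)$ is bounded by $C'R^M$, with $C'$ and $M$ independent of $z^0$. The same bound holds over the convex hull, so $|f(z^0)|\le C'R^M$. Hence $f$ is a polynomial.
\end{proof}

\section{Toggling one color}\label{sec:toggle}

In this section $g$ is small, positive and transcendental, and $q=e^{\pi\sqrt{-1}g}$. For complex $p$ we put $[p]=\sin(\pi gp)/\sin(\pi g)$. We work with $U=U_q(\fsl_2)$ and the coproduct
\[
\Delta E=E\otimes1+K\otimes E,\qquad \Delta F=F\otimes K^{-1}+1\otimes F .
\]
Let $V_m$ be the irreducible module of highest weight $m$, and let $e_+$ and $e_-=Fe_+$ be the basis of $V_1$. For a vector $u$ in any module, put $Yu=u\otimes e_+$.

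\begin{definition}
Let $y_1>\dots>y_N>y_{N+1}=0$ and $\re z>-g$. For $n\ge0$, define $\Psi_n(z;y)\in V_1^{\otimes N}$ by
\[
\Psi_n(z;y)=\sum_{k_1+\dots+k_N=n}F^{k_N}Y\cdots F^{k_1}Y\,1\cdot\int\prod_at_a^{z+g-1}\prod_{a,r}|t_a-y_r|^{-g}\prod_{a<b}|t_a-t_b|^{2g}\,dt .
\]
Here $1$ spans $V_0$, and the integral is over $t_1>\dots>t_n$ with exactly $k_r$ variables in $(y_{r+1},y_r)$.
\end{definition}

\begin{definition}
On a direct sum of modules $V_m$, define $A(z)$ by
\[
A(z)\,F^{(m-k)}v=\frac{\sigma_{m,k}(z)}{\sigma_{m,m-k}(-z)}\,F^{(k)}v\qquad(0\le k\le m)
\]
for every highest weight vector $v$ of weight $m$.
\end{definition}

This operator commutes with module homomorphisms and satisfies $A(z)A(-z)=1$. For the finitely many $m$ that we need, $\sigma_{m,k}(z)$ is finite and nonzero when $z\notin\RR$ or $|\re z|<g/2$. The following identity is our analogue of the toggle.

\begin{prop}\label{prop:toggle}
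For $0\le n\le N$ and $|\re z|<g/2$,
\[
\Psi_n(z;y)=(y_1\cdots y_N)^z\,A(z)\,\Psi_{N-n}(-z;y).
\]
\end{prop}

We will show that the two sides satisfy the same differential equation and have the same leading terms. Put $\theta_r=y_r\partial/\partial y_r$ and
\[
\mathcal L_z=\sum_r(\theta_r^2-z\theta_r)+g\sum_{r<r'}\frac{y_r+y_{r'}}{y_r-y_{r'}}(\theta_r-\theta_{r'}).
\]

\begin{lemma}\label{lem:pde}
We have $\mathcal L_z\Psi_n(z;y)=0$ in the sense of distributions.
\end{lemma}

\begin{proof}
We first write each coordinate of $\Psi_n$ as a single integral. For an $n$-subset $J\subseteq\{1,\dots,N\}$, let $e_J$ be the basis vector with $e_-$ in the positions of $J$. Expand each $F$ by the coproduct. Each variable then lowers one factor $r$, and $y_r$ must exceed that variable. Call the variable $t_r$. It contributes $q^{-1}$ for each $r'>r$ with $y_{r'}>t_r$, and a further $q^2$ if that factor has already been lowered, that is, if $t_{r'}>t_r$. So the coefficient of $e_J$ is the integral over $0<t_r<y_r$ $(r\in J)$ of
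\[
\mathcal K=\prod_{r\in J}\Big(t_r^{z+g-1}\prod_{r'\le r}(y_{r'}-t_r)^{-g}\prod_{r'>r}(t_r-y_{r'})^{-g}\Big)\prod_{\substack{r<r'\\ r,r'\in J}}(t_r-t_{r'})^{2g},
\]
where negative numbers are given the argument $\pi$.

Now let the $y_r$ be complex, with $\pi/2>\arg y_1>\dots>\arg y_N>0$. Integrate each $t_r$ along the segment from $0$ to $y_r$, taking all arguments in $(0,3\pi/2)$. Call the result $\Psi_J$. It is holomorphic in $(y,g,z)$ for $\re g<1$ and $\re(z+g)>2n\max(0,-\re g)$. For our values of $g$ and $z$, it tends locally uniformly to the coefficient of $e_J$ as the $\arg y_r$ tend to $0$. This follows by dominated convergence, using $|t-y|\ge\big||t|-|y|\big|$. It therefore suffices to prove that $\mathcal L_z\Psi_J=0$.

For $a\in J$ put $u_{ar}=y_r/(t_a-y_r)$, and put $U_r=\sum_au_{ar}$ and $W_r=\sum_au_{ar}^2$. Then
\[
\theta_r\mathcal K=gU_r\mathcal K,\qquad\theta_r^2\mathcal K=(g^2U_r^2+gU_r+gW_r)\mathcal K .
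\]
The identities
\[
\frac{t_au_{ar}-t_bu_{br}}{t_a-t_b}=-u_{ar}u_{br},\qquad u_{ar}u_{ar'}=\frac{y_{r'}u_{ar}-y_ru_{ar'}}{y_r-y_{r'}}
\]
give
\[
\frac1{\mathcal K}\sum_{a,r}\frac{\partial(t_au_{ar}\mathcal K)}{\partial t_a}
=\sum_r\Big(-U_r-W_r-gU_r^2+(z+g-gN)U_r-2gU_r\sum_{r'\ne r}\frac{y_{r'}}{y_r-y_{r'}}\Big).
\]
Multiplying by $-g$ shows that $\mathcal L_z\mathcal K=-g\sum_{a,r}\partial(t_au_{ar}\mathcal K)/\partial t_a$. When $\re g<-2$ and $\re z$ is large, we may differentiate under the integral sign and there are no boundary terms. So $\mathcal L_z\Psi_J=0$ in that range, and hence in general by analytic continuation.
\end{proof}

To describe the leading terms, put
\[
T_0(z)=Y,\qquad T_1(z)=B(z+g,1-g)\,FY+B(-z,1-g)\,YF .
\]
For $a\in\{0,1\}^N$, define $\Lambda_a(z)\in V_1^{\otimes N}$ by $\Lambda_\varnothing=1$ and
\[
\Lambda_{(a_1,\dots,a_N)}(z)=T_{a_N}(z)\,\Lambda_{(a_1,\dots,a_{N-1})}\big(z-g(1-2a_N)\big).
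\]

\begin{lemma}\label{lem:series}
Let $z\notin\RR$ and $\re z>-g$, and put $\zeta_r=y_{r+1}/y_r$ for $r<N$. Then
\[
\Psi_n(z;y)=\sum_{a_1+\dots+a_N=n}y^{\eta(a;z)}f_a(\zeta),\qquad
\eta_r(a;z)=a_rz+ga_r(a_r-1)+g\sum_{r'>r}(2a_ra_{r'}-a_r-a_{r'}),
\]
where the $a_r$ are nonnegative integers and the power series $f_a$ converge for $|\zeta_r|<1$. If $a\in\{0,1\}^N$, then $f_a(0)=\Lambda_a(z)$.
\end{lemma}

\begin{proof}
Fix one term in the definition of $\Psi_n$, and list the $t_a$ and $y_r$ together as $u_1>u_2>\cdots$. Write each factor $(u_a-u_b)^c$ as $u_a^c(1-u_b/u_a)^c$ and expand it by the binomial series. As in Lemma~\ref{lem:int}, we may integrate term by term. On an interval $(y',y)$ containing $k$ variables, we use
\[
\int_{y>t_1>\dots>t_k>y'}\prod_lt_l^{p_l}\frac{dt_l}{t_l}
=\sum_{j=0}^k\frac{y^{p_1+\dots+p_j}}{\prod_{l\le j}(p_l+\dots+p_j)}\cdot\frac{(-1)^{k-j}(y')^{p_{j+1}+\dots+p_k}}{\prod_{l>j}(p_{j+1}+\dots+p_l)} .
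\]
For the last interval $y'=0$, and only $j=k$ occurs. The choice of $j$ \emph{cuts} one gap of the interval. It attaches the variables above the cut to $y$ and those below it to $y'$. If $a_r$ variables are attached to $y_r$, the resulting monomial is $y^{\eta(a;z)}\prod_r\zeta_r^{M_r}$, where $M_r$ is the number $N_j$ of the cut gap between $y_r$ and $y_{r+1}$. Put $M_N=0$.

There is one denominator for each uncut gap $j$ of the $r$th interval. It is the sum of a positive integer multiple of $z$, a bounded real number, and $\pm(N_j-M_r)$. Since $z\notin\RR$, its modulus is at least $c(1+N_j)/(1+M_r)$ for some $c>0$. Powers of $1+M_r$ are absorbed by $\zeta_r^{M_r}$, so the series converge absolutely by Lemma~\ref{lem:sum}.

The constant term of $f_a$ collects the terms with all $M_r=0$, in which only pairs attached to the same point are expanded. Let $a\in\{0,1\}^N$ and $a_r=1$, and put $z_r=z-g\sum_{r'>r}(1-2a_{r'})$. If the variable attached to $y_r$ lies below $y_r$, it contributes the operator $FY$ with coefficient
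\[
\sum_l\frac{b_l(-g)}{z_r+g+l}=B(z_r+g,1-g).
\]
If it lies above $y_r$, it contributes $YF$ with coefficient $\sum_lb_l(-g)/(l-z_r)=B(-z_r,1-g)$. For $r=1$ the second case does not occur, which agrees with $F1=0$. So $f_a(0)=T_{a_N}(z_N)\cdots T_{a_1}(z_1)1=\Lambda_a(z)$.
\end{proof}

\begin{lemma}\label{lem:CG}
As maps $V_m\to V_m\otimes V_1$, we have $T_1(z)A(z+g)=A(z)T_0$. Consequently $\Lambda_a(z)=A(z)\Lambda_{\bar a}(-z)$, where $\bar a_r=1-a_r$.
\end{lemma}

\begin{proof}
Let $v$ be a highest weight vector of $V_m$. The vectors $h^+=Yv$ and $h^-=[m]FYv-[m+1]YFv$ are killed by $E$, and have weights $m+1$ and $m-1$. The coproduct gives $F^2Y-[2]FYF+YF^2=0$, and hence $YF^k=[k]F^{k-1}YF-[k-1]F^kY$. We will use
\[
[a+1][p]-[a][p+1]=[p-a],\qquad [a+1][p+1]-[a][p]=[p+a+1].
\]
The first of these gives
\[
YF^{(k)}v=\frac{[m+1-k]\,F^{(k)}h^+-F^{(k-1)}h^-}{[m+1]},
\]
where $F^{(-1)}=0$. Put $p=z/g$. Euler's reflection formula gives $B(-z,1-g)=-B(z+g,1-g)[p+1]/[p]$. Therefore
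\[
T_1(z)F^{(k)}v=\frac{B(z+g,1-g)}{[p][m+1]}\Big([k+1][p-m+k]\,F^{(k+1)}h^++[p+k+1]\,F^{(k)}h^-\Big).
\]

Now rescale. Put $v_k(z)=\sigma_{m,k}(z)F^{(k)}v$ and $h^\pm_k(z)=\sigma_{m\pm1,k}(z)F^{(k)}h^\pm$, and let these be zero when $k$ is out of range. Then $A(z)$ sends $v_{m-k}(-z)$ to $v_k(z)$, and it sends $h^\pm_{m\pm1-k}(-z)$ to $h^\pm_k(z)$. The quotients of the products \eqref{eq:sigma} telescope. Using the reflection formula to remove sines, the last two displays become
\begin{align*}
T_0\,v_k(z-g)&=\phi_+(z,k)\,h^+_k(z)+\phi_-(z,k)\,h^-_{k-1}(z),\\
T_1(z)\,v_k(z+g)&=\phi_+(-z,m-k)\,h^+_{k+1}(z)+\phi_-(-z,m-k)\,h^-_k(z),
\end{align*}
where
\[
\phi_+(z,k)=\frac{\Gamma(z)\,\Gamma((m+1)g)}{\Gamma(z+kg)\,\Gamma((m+1-k)g)},\qquad
\phi_-(z,k)=\frac{-\Gamma(z)\,\Gamma(1-g)\,\Gamma(1-mg)}{[m+1]\,\Gamma(1+z-(m+1-k)g)\,\Gamma(1-kg)} .
\]
So $T_1(z)A(z+g)$ and $A(z)T_0$ agree on every vector $v_{m-k}(-z-g)$, which proves the first claim.

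The second claim follows by induction on $N$. If $a_N=1$, apply the first claim. If $a_N=0$, exchange $(a,z)$ with $(\bar a,-z)$ and use $A(z)A(-z)=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:toggle}]
Both sides are holomorphic in $z$, so we may assume that $z\notin\RR$ and that $z$ avoids a countable set. The terms in Lemma~\ref{lem:series} have the same degree of homogeneity in $y$ and different monodromies in $\zeta$. So by Lemma~\ref{lem:pde}, each term is separately killed by $\mathcal L_z$.

Suppose that $y^{\eta(a;z)}f(\zeta)$ is a nonzero solution, where $f$ is a power series. Take a monomial of $f$ of least degree and write it as $y^l$, with $l\in\mathbb Z^N$. Then $\eta=\eta(a;z)+l$ satisfies
\[
\sum_r\big(\eta_r^2-z\eta_r+g(N+1-2r)\eta_r\big)=0 .
\]
The left side is a polynomial in $z$. Its coefficient of $z^2$ is $\sum_ra_r(a_r-1)$. Its constant term is an integer polynomial in the transcendental number $g$, with constant coefficient $\sum_rl_r^2$. So it is a nonzero polynomial unless $a\in\{0,1\}^N$ and $l=0$. We exclude the zeros of all these nonzero polynomials, and their negatives. Then $f_a=0$ unless $a\in\{0,1\}^N$, and in that case a solution $y^{\eta(a;z)}f$ is determined by $f(0)$. The same holds with $-z$ in place of $z$.

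Finally, $\mathcal L_z\circ(y_1\cdots y_N)^z=(y_1\cdots y_N)^z\circ\mathcal L_{-z}$, and $\eta_r(a;z)=z+\eta_r(\bar a;-z)$ for $a\in\{0,1\}^N$. So the two sides of the proposition are sums of solutions with the same exponents. Their leading coefficients agree by Lemmas~\ref{lem:series} and~\ref{lem:CG}.
\end{proof}

\section{The reflection formula}\label{sec:refl}

We return to $\fg$ and fix a node $i$. Let $U$ act on $V$ through $E_i$, $F_i$ and $K_i$, so that $g=g_i$, and write $A_i(z)$ for the resulting operator on $V$. For any weight $\nu$ of $V$, put
\[
\bS_\nu(\xi)=\sum_\bi I_\bi(\xi)\,F_\bi v_\lambda\in V[\nu].
\]
If $\dim V[\nu]=1$, then $\bS_\nu=S_\nu v_\nu$.

\begin{lemma}\label{lem:tensor}
Let $j_1,\dots,j_N$ be nodes different from $i$. Put $m_0=\langle\lambda,\alpha_i^\vee\rangle$, $m_r=-\langle\alpha_{j_r},\alpha_i^\vee\rangle$ and $M=\sum_{r\geq0}m_r$. There is a $U$-homomorphism $\varphi\colon V_1^{\otimes M}\to V$ such that, for all $k_0,\dots,k_N$,
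\[
\varphi\big(F^{k_N}Y^{m_N}\cdots F^{k_1}Y^{m_1}F^{k_0}Y^{m_0}1\big)=F_i^{k_N}F_{j_N}\cdots F_i^{k_1}F_{j_1}F_i^{k_0}v_\lambda .
\]
\end{lemma}

\begin{proof}
The vector $e=e_+^{\otimes m}$ generates a direct summand $V_m$ of $V_1^{\otimes m}$. This settles the case $N=0$. For the induction step, let $X$ be finite-dimensional, let $\varphi\colon X\to V$ be a homomorphism, let $j\ne i$, and put $m=-\langle\alpha_j,\alpha_i^\vee\rangle$. It suffices to construct a homomorphism $X\otimes V_m\to V$ sending $u\otimes e$ to $F_j\varphi(u)$.

This assignment commutes with $K$, and it commutes with $E$ because $[E_i,F_j]=0$. Let $\mathcal M_m$ be the Verma module with highest weight vector $e$. Then $X\otimes\mathcal M_m$ is freely generated over $\CC[F]$ by $X\otimes e$, so it is induced from the subalgebra generated by $E$ and $K^{\pm1}$. The assignment therefore extends to $X\otimes\mathcal M_m$. Its restriction to $X\otimes\mathcal M_{-m-2}$ corresponds to a homomorphism from $\mathcal M_{-m-2}$ to an integrable module, and so is zero. Hence it factors through $X\otimes V_m$.
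\end{proof}

\begin{prop}\label{prop:refl}
For every weight $\nu$ of $V$ and every $\xi\in T(\mathcal E_i)$,
\[
\bS_\nu(\xi)=A_i(\xi_i)\,\bS_{s_i\nu}(s_i\xi).
\]
\end{prop}

\begin{proof}
Both sides converge absolutely by Lemma~\ref{lem:int}. Fix the sequence $j_1,\dots,j_N$ of colors other than $i$, and the positions $1=y_0>y_1>\dots>y_N$ of the corresponding variables. Use the notation of Lemma~\ref{lem:tensor}. If the words for $\nu$ have $n$ letters $i$, then $\langle\nu,\alpha_i^\vee\rangle=M-2n$, so the words for $s_i\nu$ have $M-n$ letters $i$.

Sum over all ways of inserting $n$ letters $i$, and integrate over their variables the factors of the integrand that involve them. This gives
\[
\Theta_n(z)=\sum_{k_0+\dots+k_N=n}F_i^{k_N}F_{j_N}\cdots F_{j_1}F_i^{k_0}v_\lambda\int\prod_at_a^{z+g-1}\prod_{a,r}|t_a-y_r|^{-gm_r}\prod_{a<b}|t_a-t_b|^{2g}\,dt,
\]
with $z=\xi_i$ and with $k_r$ ordered variables in $(y_{r+1},y_r)$.

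Apply Proposition~\ref{prop:toggle} to $M$ points, and let $m_r$ of them tend to $y_r$ for each $r$. Since $g$ is small, the integrands are uniformly integrable near these points by H\"older's inequality. So the terms with a variable between two merging points tend to zero, and the other terms converge. After applying $\varphi$, the limit of $\Psi_n(z)$ is $\Theta_n(z)$. (When $m_r=0$, the point $y_r$ merely subdivides an interval of integration.) As $\varphi$ commutes with $A(z)$, we obtain
\[
\Theta_n(\xi_i)=\prod_ry_r^{m_r\xi_i}\cdot A_i(\xi_i)\,\Theta_{M-n}(-\xi_i).
\]
Now $(s_i\xi)_i=-\xi_i$ and $(s_i\xi)_{j_r}=\xi_{j_r}+m_r\xi_i$. So multiplying by the remaining factors of the integrand, integrating over the $y_r$, and summing over $j_1,\dots,j_N$ gives the result.
\end{proof}

For a weight $\nu$ of multiplicity one, put $R_\nu=S_\nu/G_\nu$. When $\fg$ is infinite-dimensional we assume, as in the theorem, that $\nu$ is extremal.

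\begin{corollary}\label{cor:R}
The function $R_\nu$ is holomorphic of polynomial growth on each $T(\mathcal D_i)$. On $T(\mathcal E_i)$ we have $R_\nu(\xi)=c\,R_{s_i\nu}(s_i\xi)$ for a nonzero constant $c$. If $\nu$ is extremal and Definition~\ref{def:norm} uses the node $i$ for $\nu$, then $c=C_{m,m}(g_i)$.
\end{corollary}

\begin{proof}
On $T(\mathcal D_i)$, the function $1/G_\nu$ is a product of factors $\Gamma(u+b)/\Gamma(u)$ with $\re u>0$ and $b=1+O(\gamma)$. These are holomorphic of polynomial growth, so the first claim follows from Lemma~\ref{lem:int}(1).

Put $k=a_{\alpha_i}(\nu)$, let $v'$ span $V[\nu+k\alpha_i]$, and let $m$ be its weight for $U$. By Lemma~\ref{lem:weights}(1), the vectors $F_i^{(k)}v'$ and $F_i^{(m-k)}v'$ span $V[\nu]$ and $V[s_i\nu]$. So Proposition~\ref{prop:refl} says that $S_\nu(\xi)/\sigma_{m,k}(\xi_i)$ is a nonzero constant times $S_{s_i\nu}(s_i\xi)/\sigma_{m,m-k}(-\xi_i)$.

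The factors for $\alpha_i$ in $G_\nu(\xi)$ and $G_{s_i\nu}(s_i\xi)$ are $\sigma_{m,k}(\xi_i)/C_{m,k}$ and $\sigma_{m,m-k}(-\xi_i)/C_{m,m-k}$. For $\alpha\neq\alpha_i$, the factor for $\alpha$ in the first product equals the factor for $s_i\alpha$ in the second. This proves the second claim. In the situation of the last claim we have $k=m$, and we may take $v'=v_{s_i\nu}$, so that $F_i^{(m)}v'=v_\nu$.
\end{proof}

\section{Proof of the Selberg integral formula}\label{sec:proof}

For extremal $\nu$, Corollary~\ref{cor:R} and induction on $\hgt(\lambda-\nu)$ give $R_\nu=\kappa_\nu$. In the next two propositions $\fg$ is finite-dimensional and semisimple, and $\nu$ is any weight of multiplicity one.

\begin{prop}\label{prop:const}
The function $R_\nu$ is constant.
\end{prop}

\begin{proof}
Let $s_{i_1}\cdots s_{i_L}$ be a reduced word for the longest element of $W$, and put $w_l=s_{i_1}\cdots s_{i_l}$. Consider the sequence of convex sets
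\[
\mathcal D_{i_1},\ w_1\mathcal D_{i_1},\ w_1\mathcal D_{i_2},\ w_2\mathcal D_{i_2},\ \dots,\ w_{L-1}\mathcal D_{i_L},\ w_L\mathcal D_{i_L}.
\]
On the tube over $w_l\mathcal D_j$, take the function $R_{w_l^{-1}\nu}(w_l^{-1}\xi)$. The functions for $w_l\mathcal D_{i_l}$ and $w_l\mathcal D_{i_{l+1}}$ agree on the overlap. The functions for $w_{l-1}\mathcal D_{i_l}$ and $w_l\mathcal D_{i_l}$ are proportional over $w_{l-1}\mathcal E_{i_l}$, by Corollary~\ref{cor:R}. The first set contains a translate of the dominant cone, and the last contains a translate of its negative. After rescaling the functions by constants, Lemma~\ref{lem:tube} shows that $R_\nu$ is a polynomial.

Let $\omega$ lie in the open dominant cone, and let $\tau\to+\infty$. By Stirling's formula, $1/G_\nu(\tau\omega)=O(\tau^{\sum_\alpha a_\alpha(\nu)+O(\gamma)})$. Lemmas~\ref{lem:int}(2) and~\ref{lem:weights}(2) now give $R_\nu(\tau\omega)=O(\tau^{O(\gamma)})=o(\tau)$. A polynomial with this property for an open set of directions $\omega$ is constant.
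\end{proof}

\begin{prop}\label{prop:value}
We have $R_\nu=\kappa_\nu$.
\end{prop}

\begin{proof}
We have $R_\lambda=1$. Let $\nu\ne\lambda$, and let $i,k,m,\nu'$ be as in Definition~\ref{def:norm}. We must show that $R_\nu=C_{m,k}(g_i)R_{\nu'}$.

\emph{Step 1: a residue.} We compute the residue of $S_\nu$ along $\xi_i=-kg_i$, taking $\re\xi_j$ large for $j\ne i$ and using the series in Lemma~\ref{lem:int}(3). A word with nonzero coefficient ends in at most $k$ letters $i$. A suffix consisting of $l$ letters $i$ has $B_a=l(\xi_i+lg_i)$, and every other suffix has $\re B_a>0$. So the pole comes only from the words $\bi'i^k$, where $\bi'$ is a word for $\nu'$. It comes only from those terms in which $N_a=0$ at the gap before the suffix $i^k$.

In these terms no pair straddles that gap, so the series factors into a series for $\bi'$ and a series for $i^k$. On the hyperplane $\xi_i=-kg_i$ we have
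\[
\xi(\beta+k\alpha_i)+\tfrac\gamma2(\beta+k\alpha_i,\beta+k\alpha_i)=(s_i\xi)(\beta)+\tfrac\gamma2(\beta,\beta),
\]
so the first factor is $I_{\bi'}(s_i\xi)$. The second factor depends only on $k$ and $g_i$. Also $c_{\bi'i^k}=[k]!\,c_{\bi'}$. Hence the residue of $S_\nu$ is $S_{\nu'}(s_i\xi)$ times a number depending only on $k$ and $g_i$. By the case of $\fsl_2$ (Example~\ref{ex:selberg}), this number is the residue of $\sigma_{m,k}$ at $-kg_i$, which is nonzero.

Let $G_\nu^\circ$ be $G_\nu$ without its factor $\sigma_{m,k}(\xi_i)/C_{m,k}(g_i)$ for $\alpha_i$. We conclude that
\begin{equation}\label{eq:ratio}
R_\nu=C_{m,k}(g_i)\,R_{\nu'}\,Q,\qquad Q=\frac{G_{\nu'}(s_i\xi)}{G^\circ_\nu(\xi)}\bigg|_{\xi_i=-kg_i}.
\end{equation}
By induction the constants $R_\nu$ are all nonzero, and so $Q$ is a nonzero constant.

\emph{Step 2: $Q=1$.} For $\alpha>0$ with $\alpha\ne\alpha_i$, put
\[
e_\alpha(\nu)=\sum_{j=1}^{a_\alpha(\nu)}\big(\gamma(\nu,\alpha)+2jg_\alpha-1\big),\qquad\delta_\alpha=e_\alpha(\nu')-e_\alpha(\nu).
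\]
Let $\xi$ tend to infinity in a direction $\omega$ with $\omega(\alpha_i)=0$ and $\omega(\alpha_j)>0$ for $j\neq i$. The product $G_{\nu'}$ has no factor for $\alpha_i$, and $s_i\omega=\omega$. So Stirling's formula gives
\begin{equation}\label{eq:delta}
\sum_\alpha\delta_\alpha=0,\qquad Q=\prod_\alpha\omega(\alpha)^{\delta_\alpha}.
\end{equation}
Let $n_\alpha$ be the greatest common divisor of the coefficients of the $\alpha_j$, $j\ne i$, in $\alpha$. Two of the linear forms $\omega\mapsto\omega(\alpha)/n_\alpha$ are either equal or not proportional. As $Q$ does not depend on $\omega$, these forms cancel, leaving $Q=\prod_\alpha n_\alpha^{\delta_\alpha}$. It therefore suffices to show that $\sum_{n\mid n_\alpha}\delta_\alpha=0$ for every prime power $n$.

The roots $\pm\alpha$ with $n\mid n_\alpha$, together with $\pm\alpha_i$, form a closed subsystem in which $\alpha_i$ is simple. Let $\fg'$ be the corresponding semisimple subalgebra. Restrict the classical module to the sum of $\fg'$ and the Cartan subalgebra. The weight space of $\nu$ lies in a single irreducible summand, where it is a one-dimensional weight space for $\fg'$. By Lemma~\ref{lem:weights}(1), this summand also contains the weight space of $\nu'$, and it gives the same numbers $a_\alpha(\nu)$ and $a_\alpha(\nu')$ for the roots $\alpha$ of $\fg'$. So the first equation of \eqref{eq:delta}, applied to $\fg'$ and this summand, is the required identity.
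\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have proved that $S_\nu=\kappa_\nu G_\nu$ for all small positive $\gamma$ outside a countable set. For fixed $x$ with $\re x_i\ge2$, both sides are holomorphic in $\gamma$ near $0$. For the left side this follows from the estimate in the proof of Lemma~\ref{lem:int} and the regularity of $c_\bi$ at $q=1$. Hence the two sides agree for all small complex $\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dc}]
We use the following dictionary; see~\cite{Pro,Ste} and~\cite[Section~2]{NO}. The diagonals of $P$, with adjacent diagonals joined, form a simply-laced Dynkin diagram. Let $\lambda$ be the fundamental weight of $D_0$. For a linear extension $p_1>\dots>p_n$, put $i_a=D(p_a)$. The expressions $s_{i_n}\cdots s_{i_1}$ obtained in this way are exactly the reduced expressions of one element $w$, and they differ only by commutations. The positive roots $\alpha$ with $w^{-1}\alpha<0$ are the hook vectors of $P$, and each of them satisfies $\langle w\lambda,\alpha^\vee\rangle=-1$.

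Take $\nu=w\lambda$. Then $a_\alpha(\nu)$ is $1$ for hook vectors and $0$ for other positive roots. If $F_\bi v_\lambda$ is a nonzero vector of weight $\nu$, then $a_{\alpha_{i_n}}(\nu)>0$. So $s_{i_n}w<w$ and $\nu+\alpha_{i_n}=s_{i_n}\nu$, which corresponds to deleting a minimal element of $P$. By induction, $\bi$ comes from a linear extension. All such words give the same vector, so they have $c_\bi=1$, and their simplices fill $\mathcal O(P)$ up to measure zero. Hence $S_\nu$ is the integral in the corollary.

Finally, $\kappa_\nu=\Gamma(1-\gamma)^n$. For the hook vector $\alpha$ of $p$ we have $\xi(\alpha)=H_p(x)-\gamma h_p$, so its factor in $G_\nu$ is
\[
\frac{\Gamma(H_p(x)-\gamma(h_p-1))}{\Gamma(1+H_p(x)-\gamma h_p)}.
\]
Multiplying by $\Gamma(1-\gamma)$ gives the stated beta function.
\end{proof}

\end{document}
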